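# Equiangular tight frames of 2d lines exist in all large dimensions, and the divisibility conjecture is false

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that an equiangular tight frame (ETF) of $2d$ vectors in $\mathbb C^d$ exists for every sufficiently large $d$. This establishes the Fallon–Iverson conjecture, and its strong form due to Iverson, Jasper and Mixon, in all but finitely many dimensions. We also construct ETFs of $2m$ vectors in long intervals of consecutive dimensions around $m$. In particular, an ETF of $2D+2$ vectors in $\mathbb C^D$ exists for almost all even $D$. This disproves the Fickus–Jasper conjecture on the parameters of complex ETFs, and the weaker divisibility conjecture that preceded it.

## 1. Introduction

An $\mathrm{ETF}(D,N)$ is a sequence of $N$ equal-norm vectors in $\mathbb C^D$ whose Gram matrix is a multiple of a rank-$D$ orthogonal projection and has off-diagonal entries of constant modulus. These are the line packings that attain the Welch bound. The basic problem is to decide for which $(D,N)$ they exist. We address two conjectures about it.

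**The $d\times2d$ conjecture.** Fallon and Iverson [5] conjectured that an $\mathrm{ETF}(d,2d)$ exists for every $d$. Iverson, Jasper and Mixon [9] conjectured further that it can be taken *2-circulant*, meaning that it consists of the columns of two circulant matrices. Their strong conjecture asks for a manifold of such frames of dimension $\lceil3d/2\rceil$ when $d\ne4$, and they proved it by computer for $d\le165$.

The known infinite families are algebraic. Conference matrices cover the case where $2d-1$ is a prime power. The doubling constructions of [5, 9] cover prime powers $d$ and pass from $d$ to $2d$. Glazyrin [8] recently added product and power constructions.

**The divisibility conjecture.** Fickus and Jasper [6, Conjecture 5.1] conjectured that for $N>2D>2$, an $\mathrm{ETF}(D,N)$ exists if and only if $N=D^2$, or $N-1$ divides $D(D-1)$, or $(D,N)$ is of their "positive" or "negative" type. The last alternative forces $D(N-1)/(N-D)$ to be an integer. As they note, this strengthens an earlier conjecture: whenever an $\mathrm{ETF}(D,N)$ with $1<D<N$ exists,

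$$\text{one of } D,\ N-D,\ N-1 \text{ divides the product of the other two.}\tag{1.1}$$

The only proved necessary conditions are Gerzon's bound $N\le D^2$, the exclusion of $D^2-D+1<N<D^2$ in [7], and the same statements with $N-D$ in place of $D$.

Our results are the following.

**Theorem A.** *For every sufficiently large $d$ there is a 2-circulant $\mathrm{ETF}(d,2d)$. Moreover, the set of these frames contains a smooth manifold of dimension $\lceil3d/2\rceil$.*

In particular, Hermitian complex conference matrices exist in every large even order, and the least coherence of $2d$ lines in $\mathbb C^d$ is exactly $(2d-1)^{-1/2}$ for large $d$.

**Theorem B.** *Fix $\eta>0$. Let $m=q_1q_2r$ be sufficiently large, where $r$ is odd and $q_1,q_2\in[m^\eta,m^{1/4-\eta}]$ are coprime. Let $t$ be an integer with $|t|<\min(q_1,q_2)$, and assume $t$ is even if $m$ is even. Then an $\mathrm{ETF}(m+t,2m)$ exists.*

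**Corollary.** *Fix $t\ge1$. Apart from a set of $m$ of density zero, an $\mathrm{ETF}(m-t,2m)$ exists for every odd $m$, and also for every even $m$ if $t$ is even. These frames violate (1.1) once $m>2t(2t+1)$. Hence (1.1) and Conjecture 5.1 of [6] are false.*

For example, an $\mathrm{ETF}(15^j-1,\,2\cdot15^j)$ exists for all large $j$: take $q_1=3^{\lfloor j/3\rfloor}$ and $q_2=5^{\lfloor j/3\rfloor}$.

We do not compute the thresholds. The $d\times2d$ conjecture therefore remains open for finitely many $d>165$.

**Method.** The problem reduces to finding a sequence with prescribed moduli in both space and frequency. We take two sequences, one correct in space and one correct in frequency, and move their angles by Brownian motions. The motions are coupled so that the difference of the sequences decays exponentially (§3). A Poincaré inequality shows that the angles stay random enough for the coupling to work (§4). A second-order iteration then makes the approximate solution exact (§§5–6).

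Random motion inside linearized constraints comes from discrepancy theory [3, 10] and spin-glass optimization [11, 13]. Section 4 proves a form of asymptotic freeness with dependent randomness; compare [1] for independent randomness. Correcting an error through the quadratic term goes back to Nash [12]. Passing from approximate to exact line packings was developed, with computer assistance, in [4].

**Conventions.** Throughout, $m$ is large and constants may depend on $\eta$. We write $X\lesssim Y$ or $X=O^*(Y)$ for $|X|\le(\log m)^{O(1)}Y$. Put

$$n=\lceil(\log\log m)^2\rceil,\qquad \epsilon=e^{-c_0n},$$

where $c_0>0$ is a small absolute constant. The letter $K$ denotes a quantity bounded by $\exp((\log\log m)^{O(1)})$, which may change from line to line. Thus $K^{O(n)}$ and $\epsilon^{-1}$ are again of the form $K$, and $Km^{-c}\le\epsilon$ for each fixed $c>0$. Also, $\epsilon$ is smaller than every fixed power of $1/\log m$.

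For matrices, $\|\cdot\|$ is the operator norm, $\|\cdot\|_{\rm HS}$ is the Hilbert–Schmidt norm, and $\|\cdot\|_{\rm row}$ is the largest Euclidean norm of a row. Note that $\|XY\|_{\rm row}\le\|X\|_{\rm row}\|Y\|$.

## 2. Reduction to flat sequences

Let $\hat u(k)=m^{-1/2}\sum_{x\in\mathbb Z_m}u(x)e^{-2\pi\mathrm ikx/m}$. Let $V$ be the real Hilbert space of pairs $f=(a,b)$ with $a:\mathbb Z_m\to\mathbb R$ and $b:\mathbb Z_m\to\mathbb C$. Write $|f(x)|^2=a(x)^2+|b(x)|^2$.

**Lemma 2.1.** *Let $\tau:\mathbb Z_m\to\{0,\pm1\}$ have sum $t$, and let $\rho>0$. Suppose $f\in V$ vanishes on the support of $\tau$, has $|f|=\rho$ elsewhere, and satisfies*

$$\hat a(0)=0,\qquad|\rho\hat\tau(k)\pm\hat a(k)|=2^{-1/2}\ \ (k\ne0),\qquad|\hat b(k)|=2^{-1/2}\ \ (\text{all }k).$$

*Then an $\mathrm{ETF}(m+t,2m)$ exists.*

*Proof.* Each matrix

$$U(x)=\tau(x)I+\rho^{-1}\begin{pmatrix}a(x)&b(x)\\ \overline{b(x)}&-a(x)\end{pmatrix}$$

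is a Hermitian involution of trace $2\tau(x)$. Conjugating their direct sum by the Fourier transform gives a Hermitian involution $U$ of order $2m$ with four circulant blocks. Its diagonal entries equal $t/m$, and its other entries have modulus $\rho^{-1}(2m)^{-1/2}$. So $(I+U)/2$ is the required Gram matrix. ∎

Sections 3–6 prove the following theorem. It allows some values of $f$ and $\hat a$ to be prescribed.

**Theorem C.** *Fix $0<\eta<1/4$ and let $m$ be large. Let $\Omega=-\Omega\subset\mathbb Z_m$ contain $\{k:2k=0\}$, with $|\Omega|\le m^{1-\eta}$. Let $H$ be either empty, or a subgroup with $|H|\le m^{1/2-\eta}$ such that $\Omega$ is a union of residue classes modulo $|H|$. Let $f_0=(a_0,b_0)\in V$ satisfy*

- *$|f_0|\le2$ on $H$, and $|\hat a_0|\le2$ on $\Omega$;*
- *$|f_0|\le m^{-\eta}$ off $H$, $|\hat a_0|\le m^{-\eta}$ off $\Omega$, and $|\hat b_0|\le m^{-\eta}$ everywhere.*

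*Then there is $f\in V$ such that $f=f_0$ on $H$, $|f|$ is constant off $H$, and*

$$\hat a=\hat a_0\text{ on }\Omega,\qquad|\hat a|=2^{-1/2}\text{ off }\Omega,\qquad|\hat b|=2^{-1/2}\text{ everywhere}.\tag{2.1}$$

*If $H$ is empty, the map $f\mapsto(|f(x)|^2)_x$, restricted to the torus defined by (2.1), has rank $m-1$ at this solution.*

### Proof of Theorem A

Take $m=d$, $H=\emptyset$, $\Omega=\{k:2k=0\}$ and $b_0=0$. Let $\hat a_0=0$, except that $\hat a_0(m/2)=2^{-1/2}$ if $m$ is even. Apply Theorem C, and then Lemma 2.1 with $\tau=0$.

Each $(I+U(x))/2$ equals $v_x^*v_x$ for a unit row vector $v_x\in\mathbb C^2$, unique up to phase. The two circulant matrices with eigenvalues $(v_{x,1})_x$ and $(v_{x,2})_x$ form the frame.

The torus (2.1) has dimension $m+\lfloor(m-1)/2\rfloor$, and $\sum_x|f(x)|^2$ is constant on it. By the rank statement, the nearby solutions form a manifold of dimension $\lceil m/2\rceil$. The phases of the $v_x$ add $m$ dimensions. ∎

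### Proof of Theorem B

By Theorem A we may assume $t\ne0$. We may also assume $q_1$ is odd. Let $H_j\le\mathbb Z_m$ have order $q_j$, and put

$$H=H_1\oplus H_2,\qquad\Omega=\{k:q_1\mid k\text{ or }q_2\mid k\},\qquad\rho^2=\frac{2m-1}{2(m-t^2/m)}.$$

Write $t=q_2s_1-q_1s_2$ with $0<s_1<q_1$. The bound on $|t|$ gives $0<s_2<q_2$. Choose subsets $H_j'\subset H_j$ of size $s_j$. Let $\tau$ vanish off $H$, and set

$$\tau(y+z)=1_{H_1'}(y)-1_{H_2'}(z)\qquad(y\in H_1,\ z\in H_2).$$

Then $\sum\tau=t$. The function $\hat\tau$ is supported on $\Omega$, is constant on classes modulo $q_1q_2$, and has modulus at most $m^{-2\eta}$. If $m$ is even, then $s_2$ is even, and we choose $H_2'$ with $\sum_{z\in H_2'}(-1)^z=0$. This gives $\hat\tau(m/2)=0$.

We define a real sequence $a_1$ with $\hat a_1$ supported on $\Omega$. For each class $\Gamma\subset\Omega$, choose $c_\Gamma\in\mathbb C=\mathbb R^2$ perpendicular to the value of $\hat\tau$ on $\Gamma$, with $|c_\Gamma|^2+\rho^2|\hat\tau|^2=1/2$. Take $c_\Gamma$ imaginary if $\Gamma=-\Gamma$. Each class has odd size $r$.

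- If $\Gamma\ne-\Gamma$, treat just one of these two classes. Split it into pairs and one leftover point. Assign $c_\Gamma,-c_\Gamma$ to each pair in an independent random order, and assign $c_\Gamma$ to the leftover point. Extend to $-\Gamma$ by conjugation.
- If $\Gamma=-\Gamma$, do the same with the pairs $\{k,-k\}$. The leftover point is $0$ or $m/2$. Set $\hat a_1(0)=0$ and $\hat a_1(m/2)=2^{-1/2}$.

By Hoeffding's inequality, some choice gives $\|a_1\|_\infty\le m^{-\eta/3}$. On $H$ the pairs cancel, so $|a_1|\le(q_1+q_2)/\sqrt m$ there. By Parseval, $\sum\tau a_1=0$.

Let $u_y=\sum_za_1(y+z)$ and $v_z=\sum_ya_1(y+z)$ be the row and column sums on $H$. They are $O(m^{-2\eta})$. The identity $\sum\tau a_1=0$ says that $\sum_{H_1'}u=\sum_{H_2'}v$, and the same then holds for the complementary subsets. Define $a_0=a_1$ off $H$, and $a_0=0$ on the support of $\tau$. On $H_1'+H_2'$ put

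$$a_0(y+z)=\frac{u_y}{s_2}+\frac{v_z}{s_1}-\frac1{s_1s_2}\sum_{H_1'}u,$$

and use the analogous formula on $(H_1\setminus H_1')+(H_2\setminus H_2')$.

Then $a_0-a_1$ is supported on $H$ and has zero row and column sums. Hence $\hat a_0=\hat a_1$ on $\Omega$. Let $b_0=(\rho^2-a_0^2)^{1/2}$ at the points of $H$ where $\tau=0$, and $b_0=0$ elsewhere. Both $\hat b_0$ and $\hat a_0-\hat a_1$ are $O(|H|/\sqrt m)$, so Theorem C applies with $\eta/3$.

The resulting $f$ satisfies the Fourier conditions of Lemma 2.1. Moreover,

$$\|f\|_2^2=\tfrac{2m-1}2-\rho^2\big(\|\tau\|_2^2-t^2/m\big)=\rho^2\big(m-\|\tau\|_2^2\big).$$

So the constant value of $|f|$ off $H$ is $\rho$, and Lemma 2.1 applies. ∎

### Proof of the Corollary

Fix a small $\eta$ and let $X\to\infty$. By the Turán–Kubilius inequality, all but a proportion $O(1/\log(1/\eta))$ of the integers in $[X,2X]$ have two distinct prime factors in $[(2X)^\eta,X^{1/5}]$. All but $o(X)$ have 2-part at most $\log X$. Take $q_1$ to be one of the primes, and $q_2$ to be the other times the 2-part. Theorem B applies, and letting $\eta\to0$ gives the density statement.

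For $(D,N)=(m-t,2m)$ we have

$$\begin{aligned}(N-D)(N-1)&\equiv2t(2t-1)&&\pmod D,\\ D(N-1)&\equiv2t(2t+1)&&\pmod{N-D},\\ 4D(N-D)&\equiv1-4t^2&&\pmod{N-1}.\end{aligned}$$

None of these residues is zero when $m>2t(2t+1)$. ∎

## 3. A diffusion on a torus

### Blocks and angles

Let $\mathcal H=V\oplus V$, with spatial coordinates on the first copy and Fourier coordinates on the second. This splits $\mathcal H$ orthogonally into the blocks below. Each block $i$ has its own angles $\omega_i$, a parametrized point $\varphi_i(\omega_i)$, and a symmetric matrix $B_i$.

| Block | Coordinate | $\omega_i$ | $\varphi_i$ | $B_i$ |
|---|---|---|---|---|
| spatial, $x\in\mathbb Z_m$ | $f(x)\in\mathbb R\oplus\mathbb C$ | $(\theta,\psi)$ | $(\cos\theta,\ e^{\mathrm i\psi}\sin\theta)$ | $\operatorname{diag}(0,\cos\theta)$ |
| $a$-block, $0<k<m/2$ | $\sqrt2\,\hat a(k)\in\mathbb C$ | $\psi$ | $e^{\mathrm i\psi}$ | $0$ |
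| $b$-block, $k\in\mathbb Z_m$ | $\hat b(k)\in\mathbb C$ | $\psi$ | $2^{-1/2}e^{\mathrm i\sqrt2\psi}$ | $0$ |
| special, $2k=0$ | $\hat a(k)\in\mathbb R$ | $\psi$ | $\cos\psi$ | $\cos\psi$ |

The angles range over a flat torus $\mathbb T$, giving a map $\varphi:\mathbb T\to\mathcal H$. For a matrix $Y$, let $Y_{ij}$ be its blocks, $|Y_{ij}|$ their operator norms, and $\operatorname{bd}Y$ its block-diagonal part.

Let $F(f,f')=(f',f)$. In these coordinates $F$ is a symmetric orthogonal matrix with entries $O(m^{-1/2})$. Apart from the prescribed values, our aim is to solve $F\varphi=\varphi$.

Let $\mathcal D$ be the span of the four projections onto the $a$- and $b$-parts of the two copies of $V$. Then $F\mathcal DF=\mathcal D$. Let $D_a$ project onto both $a$-parts, let $D_b=I-D_a$, and put $\kappa=D_a+2D_b$. These three operators commute with $F$. From the table,

$$\sum_\alpha\partial_\alpha^2\varphi=-\kappa\varphi.\tag{3.1}$$

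Let $A=D\varphi$, $B=\bigoplus B_i$ and $R=2AA^T-I$. Then $A^TA+B^2=I$, so $\|R\|\le1$. On an $a$- or $b$-block, $R$ is a reflection. On a spatial block, in the frame $(1,0),(0,e^{\mathrm i\psi}),(0,\mathrm ie^{\mathrm i\psi})$,

$$R_x=\begin{pmatrix}-\cos2\theta&-\sin2\theta&0\\-\sin2\theta&\cos2\theta&0\\0&0&-\cos2\theta\end{pmatrix}.\tag{3.2}$$

Every block of $R$ has mean zero when its angles are uniform.

### The coupling

Define

$$W_j=F(RF)^j,\qquad G=\sum_{j=0}^{n-1}W_j,\qquad E=(RF)^n,$$

$$\Pi=I+2A^TGA,\qquad\sigma=\Pi B,\qquad C=\sigma\sigma^T.$$

The matrices $W_j$, $G$ and $\Pi$ are symmetric, and $GE=E^TG$. Telescoping gives $(F-R)G=I-E$. Hence

$$I+2AA^TG=(I+F)G+E,\qquad A\Pi=\big((I+F)G+E\big)A.\tag{3.3}$$

Expanding $C=\Pi^2-(A\Pi)^T(A\Pi)$ with these identities gives

$$C=\Pi-A^T(GFE+E^TFG+E^TE)A.\tag{3.4}$$

Both (3.3) and (3.4) use only $A^TA+B^2=I$ and the definitions.

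If $E$ and $\operatorname{bd}G$ vanished, noise with covariance $C$ would move each block by a standard Brownian motion while adding no noise to $(I-F)\varphi$. We normalize to make the first property exact. Put

$$C_0=\operatorname{bd}C,\qquad J=\big(C_0+(I-C_0)^2\big)^{-1/2},\qquad\Sigma=J\,[\,\sigma,\ \ I-C_0\,].$$

These are smooth because $C_0+(I-C_0)^2\succeq\frac34I$. Let $\omega(t)$ solve the Itô equation

$$d\omega=\Sigma(\omega)\,d\beta,\qquad\omega(0)\text{ uniform on }\mathbb T,$$

where $\beta$ is a standard Brownian motion.

Since $\operatorname{bd}(\Sigma\Sigma^T)=I$, each $\omega_i(t)$ is a standard Brownian motion on its own torus. In particular, **each $\omega_i(t)$ is uniform at all times**.

The group $\mathbb Z_m\times U(1)$ acts on $V$ by translating $f$ and multiplying $b$ by a phase. It acts compatibly on $\mathbb T$ by permuting spatial blocks and translating angles. All the matrices above are equivariant, so **the law of $\omega(t)$ is invariant**.

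Let $p$ be the least power of two exceeding $\log m$. Taking a maximum of $m^{O(1)}$ random variables costs only a constant factor in $L^p$.

**Lemma 3.1.** *For $0\le t\le n$, $k\in\{2,p\}$ and smooth $u$, the law of $\omega(t)$ satisfies*

$$\|u-\mathbb Eu\|_{L^k}\le K\|\nabla u\|_{L^k}.$$

*At $t=0$ one may replace $K$ by $O(k)$.*

*Proof.* The maps $A,B,R$ are $O(1)$-Lipschitz into the Hilbert–Schmidt norm, since each block depends only on its own angles. By the product rule, $\Sigma$ is $L$-Lipschitz in that norm with $L=n^{O(1)}$. Also $\|\Sigma\|=O(n)$.

By Itô's isometry and Gronwall's inequality, two solutions driven by the same noise satisfy $\mathbb E|\omega(t)-\omega'(t)|^2\le e^{L^2t}|\omega(0)-\omega'(0)|^2$. So the semigroup satisfies $|\nabla\mathsf P_tu|^2\le e^{L^2t}\mathsf P_t|\nabla u|^2$. Now use the standard identity (see [2])

$$\mathsf P_t(u^2)-(\mathsf P_tu)^2=\int_0^t\mathsf P_s|\Sigma^T\nabla\mathsf P_{t-s}u|^2\,ds,$$

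and apply the Poincaré inequality of the uniform measure to $\mathsf P_tu$. This gives $\operatorname{Var}u\le c_t\,\mathbb E|\nabla u|^2$ with $c_t=O(1+n^2t)e^{L^2t}\le K$.

Applying this to $|u|^k$ and using Hölder's inequality gives

$$\|u\|_{L^{2k}}^2\le\|u\|_{L^k}^2+c_tk^2\|\nabla u\|_{L^{2k}}^2.$$

For centered $u$, iterate over $k=2,4,\dots,p/2$. ∎

## 4. Estimates for words in F and R

Expectations in this section refer to $\omega(t)$ for a fixed $t\in[0,n]$. All bounds are uniform in $t$.

Let $\mathcal A$ be the algebra of block-diagonal matrix functions generated by $R$ and $\mathcal D$. By (3.2) and the uniformity of the angles, each $X\in\mathcal A$ has a mean $\overline X\in\mathcal D$, in the sense that $\mathbb EX=\overline X$ outside the special blocks.

A *letter* is an $X\in\mathcal A$ of degree at most $8n$ in $R$ with $\sup\|X\|\le1$. By Bernstein's inequality, the first derivatives of its blocks are $O(n)$. It is *centered* if $\overline X=0$. A *chain* is a product

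$$Y=Z_0X_1Z_1\cdots X_\ell Z_\ell,\qquad\ell=O(n),$$

of centered letters $X_j$ and deterministic contractions $Z_j$. Its *prefixes* are the chains $Z_0X_1\cdots Z_j$ with $j<\ell$. A *reduced word* is a chain with every $Z_j=F$. Put

$$\mu_i(Y)=\Big\|\max_j|Y_{ij}|\Big\|_{L^p},\qquad\mu(Y)^2=\sum_i\mu_i(Y)^2.$$

Let $v$ be a deterministic unit vector. Differentiating one letter of $(Yv)_i$ contributes at most $O(n)\max_j|Y'_{ij}|$ to the norm of the gradient, where $Y'$ is the prefix before that letter. By Lemma 3.1,

$$\big\|((Y-\mathbb EY)v)_i\big\|_{L^p}\le K\sum_{Y'}\mu_i(Y'),\tag{4.1}$$

where the sum is over the prefixes of $Y$. We deduce that

$$\mu(Y)\le\|\mathbb EY\|_{\rm HS}+K\sum_{Y'}\mu(Y'),\tag{4.2}$$

$$\|\mathbb E[FXY]\|_{\rm HS}\le2+K\sum_{Y'}\mu(Y')\quad\text{for each centered letter }X.\tag{4.3}$$

For (4.2), let $v$ range over the coordinate vectors. For (4.3), write $\mathbb E[XY]=\mathbb E[X(Y-\mathbb EY)]+\mathbb EX\,\mathbb EY$. Since $X$ is block diagonal, (4.1) bounds the Euclidean norm of each row of the first term. In the second term, $\mathbb EX$ has rank at most two.

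**Lemma 4.1.** *Every reduced word $W$ satisfies $\mu(W)\le K$. Moreover, $\|W_{ij}\|_{L^p}\le Km^{-1/2}$ whenever $i\ne j$ or $i$ is spatial.*

*Proof.* We have $\mu(F)=O(1)$. Any longer reduced word is $FXW'$ with $W'$ reduced, and all prefixes are reduced. So (4.2) and (4.3) give the first claim by induction. The total loss is $K^{O(n)}$.

By translation invariance, $\mu_x(W)$ is the same for all $m$ spatial blocks, so $\mu_x(W)\le Km^{-1/2}$. Transposing handles spatial $j$.

Let $i\ne j$ be Fourier blocks. They carry inequivalent irreducible real representations of $\mathbb Z_m\times U(1)$, so $\mathbb EW_{ij}=0$. Differentiating $X$ in a factorization $W=W'XW''$ contributes

$$O(n)\Big(\max_{h\ne i}|W'_{ih}|+|W''_{ij}|\Big)$$

to the gradient of $W_{ij}$. Lemma 3.1 and induction on the length finish the proof. ∎

A *monomial* is a product of at most $4n$ factors, each $F$ or $R$. It is *long* if it contains $W_{n-1}$ as a consecutive subproduct. Thus $E$, $FE$, $E^TE$, the terms of $GE$ and $GFE$, and their transposes are long.

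**Lemma 4.2.** *There are random variables $\zeta\ge0$ and $\zeta_i\in[0,1]$ with*

$$\|\zeta\|_{L^p}\le Km^{-1/2},\qquad\sum_i\|\zeta_i\|_{L^p}^2\le K,\qquad\zeta_x\le\zeta\ \text{ for spatial }x,$$

*such that:*

1. *$|Y_{ij}|\le\zeta$ for every monomial $Y$ and all $i\ne j$;*
2. *$|(W_j)_{ii}|\le\zeta_i$ for $j<n$;*
3. *$|(YY^T)_{ii}|\le\epsilon^2+\zeta_i$ for every long monomial $Y$.*

*Proof.* Write $Y$, or $YY^T$, as $X_0FX_1\cdots FX_\ell$ with letters $X_j$. If an interior letter is not centered, substitute

$$X_j=\overline X_j+2\cdot\tfrac12(X_j-\overline X_j).$$

In the first resulting term, $X_{j-1}F\overline X_jFX_{j+1}$ is a single letter. In both terms, the number of $F$'s plus the number of uncentered interior letters decreases. Repeating gives

$$X+\sum c\,X'WX'',\tag{4.4}$$

where $X\in\mathcal A$ has degree at most $8n$, the $X',X''$ are letters, and the $W$ are reduced words. The number of terms and the coefficients are $2^{O(n)}$.

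Let $W$ range over the at most $K$ words that occur, together with $W_0,\dots,W_{n-1}$. Take $\zeta$ to be $K$ times the largest $|W_{ij}|$ with $i\ne j$ or $i$ spatial. Take $\zeta_i=\min(1,K\max_W|W_{ii}|)$, except that $\zeta_i=1$ on special blocks. Lemma 4.1 gives the moment bounds, and (1) and (2) follow.

For (3), note that $\mathbb E|\operatorname{tr}W|\le K\sqrt m$ for every reduced word. Centering the middle letter therefore gives, for contractions $D\in\mathcal D$,

$$\mathbb E\operatorname{tr}(W_jDW_j)=\mathbb E\operatorname{tr}\big(W_{j-1}\,\overline{RFDFR}\;W_{j-1}\big)+O(K\sqrt m).$$

The map $D\mapsto\overline{RFDFR}$ first exchanges the two copies of $V$. It then fixes the Fourier part and, by (3.2), acts on the two spatial scalars by

$$(\alpha,\beta)\mapsto\Big(\frac{\alpha+\beta}2,\ \frac{\alpha+2\beta}4\Big).$$

This last map has spectral radius $\frac12+\frac1{2\sqrt2}<1$. Iterating from $D=I$ gives $\mathbb E\|W_{n-1}\|_{\rm HS}^2\le me^{-cn}$ for an absolute $c>0$. The same bound holds for every long $Y$.

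Let $X$ be the first term in the expansion (4.4) of $YY^T$. There are at least $m/3$ blocks of each non-special kind, and $\mathbb E|X_i|$ depends only on the kind. Averaging over the blocks gives $\mathbb E|X_i|=O(e^{-cn})$. The entries of $X_i$ are trigonometric polynomials with $O(n^2)$ frequencies, and $\omega_i$ is uniform. Hence $\sup|X_i|=O(n^2e^{-cn})\le\epsilon^2$ if $c_0$ is small. This proves (3). ∎

We can now show that the two sequences approach each other.

**Lemma 4.3.** *At time $n$, $\|((I-F)\varphi)_x\|_{L^p}\lesssim\epsilon$ for every spatial block $x$.*

*Proof.* Let $\Phi=(I-F)\varphi$. By (3.1) and Itô's formula,

$$d\Phi=-\tfrac12\kappa\Phi\,dt+(I-F)A\Sigma\,d\beta.$$

By (3.3), the noise coefficient equals

$$\big[(I-F)EAB,\ \ 0\big]+(I-F)A\,\big[(J-I)\sigma,\ \ J(I-C_0)\big].$$

Put $\delta_i=\epsilon+\sqrt{\zeta_i}$. By (3.4) and Lemma 4.2, $|C_{ii}-I|\lesssim\delta_i$. The same bound holds for the blocks of $J-I$ and $J(I-C_0)$. The rows of the noise coefficient in block $x$ therefore have norm

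$$\lesssim\delta_x+\Big(m^{-1}\sum_i\delta_i^2\Big)^{1/2},$$

which is $O(\epsilon)$ in $L^p$.

At time zero, $\|\Phi_x\|_{L^p}=O(p)$ by Lemma 3.1. Solve the linear equation for $\Phi_x$ and apply the Burkholder–Davis–Gundy inequality, whose constant is $O(p)$. At time $n$ this gives $\|\Phi_x\|_{L^p}\lesssim e^{-n/2}+\epsilon\lesssim\epsilon$. ∎

The last estimate will let us adjust the variances of all blocks independently. Let $G'=G-\operatorname{bd}G$. On block-diagonal matrices, with the Hilbert–Schmidt inner product, define the self-adjoint operator

$$\mathcal T(\Lambda)=\operatorname{bd}(G'\Lambda G').$$

Let $\pi$ be the orthogonal projection onto the symmetric block-diagonal matrices orthogonal to $\mathcal D$. It is also $O(1)$-bounded in the entrywise supremum norm.

**Lemma 4.4.** $\mathbb E\|\mathcal T\pi\|^2\le Km^{-1/2}$.

*Proof.* **Fluctuations.** Regard $\mathcal T$ as a symmetric scalar matrix of order $O(m)$. Its entries are $\lesssim\zeta^2$. A row $\mathcal T_\alpha$ belonging to block $i$ has norm $\lesssim\zeta$.

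The derivative of the $i$th block row of $G$ in any unit direction has norm $\lesssim\zeta+\zeta_i$, by the product rule and Lemma 4.2. So the derivative of $\mathcal T_\alpha$ has operator norm $\lesssim\zeta(\zeta+\zeta_i)$.

Put $U=\mathcal T-\mathbb E\mathcal T$. Lemma 3.1 and Hölder's inequality give, for deterministic unit $v$,

$$\sum_\alpha\operatorname{Var}\langle U_\alpha,v\rangle\le K/m,\qquad\sum_{\alpha,\alpha'}\operatorname{Var}\langle U_\alpha,U_{\alpha'}\rangle\le K/m.$$

That is, $\|\mathbb EU^2\|\le K/m$ and $\mathbb E\|U^2-\mathbb EU^2\|_{\rm HS}^2\le K/m$. Hence $\mathbb E\|U\|^2\le Km^{-1/2}$.

**The mean.** Fix a deterministic contraction $\Lambda=\pi\Lambda$. We first claim that

$$\|\operatorname{bd}(F\Lambda F)\|_{\rm HS}=O(1).\tag{4.5}$$

A symmetric real-linear map of $\mathbb C$ has the form $z\mapsto\beta z+\gamma\bar z$ with $\beta$ real. Conjugate a family $(\beta_x,\gamma_x)$ of such maps by the Fourier transform. The $k$th diagonal block of the result is

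$$z\mapsto m^{-1/2}\big(\hat\beta(0)z+\hat\gamma(2k)\bar z\big).$$

The same formula holds for the inverse transform, with $-2k$ in place of $2k$. It also covers the $a$-parts, where multiplication by a real sequence $\alpha$ corresponds to $\beta=\gamma=\alpha$. Orthogonality to $\mathcal D$ gives $\hat\beta(0)=0$, and Parseval then gives (4.5).

Next, the angles are almost pairwise independent. Let $i\ne j$, and let $\chi,\chi'$ be nontrivial characters of bounded frequency. Then $u(t)=\mathbb E[\chi(\omega_i)\chi'(\omega_j)]$ satisfies

$$u(0)=0,\qquad u'=-\lambda u+O(\mathbb E|C_{ij}|)$$

for some $\lambda>0$, because $(\Sigma\Sigma^T)_{ij}=J_iC_{ij}J_j$. By (3.4) and Lemma 4.2, $|u|\le Km^{-1/2}$. Each entry of $R_i$ is a combination of $O(1)$ such characters. Together with (4.5), this yields

$$\|\mathbb E[RF\Lambda FR]\|_{\rm HS}\le O(1)+Km^{-1/2}\|F\Lambda F\|_{\rm HS}\le K.\tag{4.6}$$

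Call $(j,k)$ admissible if $0\le k\le j<n$ and $j\ge1$. We show by induction on $j+k$ that the chain $W_j\Lambda W_k$ then satisfies

$$\|\mathbb E[W_j\Lambda W_k]\|_{\rm HS}+\mu(W_j\Lambda W_k)\le K.$$

For $(1,1)$ the mean is bounded by (4.6). Otherwise, write the chain as $FR\cdot W_{j-1}\Lambda W_k$. Every prefix of the last factor is a reduced word or an earlier admissible chain, so (4.3) bounds the mean. The prefixes of $W_j\Lambda W_k$ itself are also of these two kinds, so (4.2) bounds $\mu$.

Transposition covers $j<k$, and (4.5) covers the block diagonal when $j=k=0$. Summing gives $\|\operatorname{bd}\mathbb E[G\Lambda G]\|_{\rm HS}\le K$. The terms $G_{ii}\Lambda_iG_{ii}$ contribute at most $K$ by Lemma 4.2. Thus

$$\|(\mathbb E\mathcal T)\pi\|_{\infty\to2}\le K.$$

Also $\|\mathbb E\mathcal T\|_{2\to\infty}\le Km^{-1/2}$. Hence $\|(\mathbb E\mathcal T)\pi\|^2=\|(\mathbb E\mathcal T)\pi(\mathbb E\mathcal T)\|\le Km^{-1/2}$. ∎

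## 5. From an approximate solution to an exact one

The estimates above do not bound the least singular value of the linearized equations, so we cannot apply Newton's method directly. The following proposition uses second derivatives instead. The notation in this section is independent of §3.

Let $\varphi$ map a Euclidean space into a Euclidean space $\mathcal Y$. Suppose both are split into $O(m)$ blocks of dimension at most three, that $\varphi_i$ depends only on $\omega_i$, and that its first three derivatives are $O(1)$.

Fix $\omega_0$. Let $A$ be a blockwise linear map and $Q$ a blockwise symmetric bilinear map. Suppose they agree with $D\varphi(\omega_0)$ and $D^2\varphi(\omega_0)$ up to $O(\epsilon)$ in each block. Extend $Q$ linearly to matrices by $Q[uv^T]=Q(u,v)$. Then $Q[Y]$ depends only on $\operatorname{bd}Y$.

Fix a subspace $\mathcal K\subset\mathcal Y$ and write $\equiv$ for congruence modulo $\mathcal K$, column by column for matrices. Call a vector *negligible* if it is congruent to one of supremum norm $\lesssim\epsilon$.

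**Proposition 5.1.** *Let $y\in\mathcal Y$, and let $S,E,B$ have operator norm $\lesssim1$. Suppose $\Pi=I-SA$ is symmetric, and put $\sigma=\Pi B$ and $C=\sigma\sigma^T$. Assume:*

- **(H1)** *$\varphi(\omega_0)-y$ and $Q[C]$ are negligible.*
- **(H2)** *$AS\equiv I-E$, and each of $E$, $E^T$, $SE$, $C-\Pi$ has row norm $\lesssim\epsilon$.*
- **(H3)** *There are linear maps $r\mapsto w(r)$ and $r\mapsto h(r)$ on $\mathcal Y$, with $w(r)$ a block-diagonal matrix, such that $Q[\Pi w(r)\Pi]+Ah(r)\equiv r$. Both maps have norm $\lesssim1$ from $\ell^2$ to $\ell^2$ and from $\ell^\infty$ to $\ell^\infty$.*

*Then for large $m$ there is $\omega$ with $\|\omega-\omega_0\|_\infty=o(1)$, $\varphi(\omega)\equiv y$, and $\operatorname{ran}D\varphi(\omega)+\mathcal K=\mathcal Y$.*

We record the estimates needed for the proof. All matrices have $O(m)$ rows and columns. For block-diagonal $w$, Cauchy–Schwarz gives

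$$\max_i|(XwY^T)_{ii}|=O(\|X\|_{\rm row}\|Y\|_{\rm row}\|w\|),\qquad\|\operatorname{bd}(XwY^T)\|_{\rm HS}=O(\|X\|\|Y\|_{\rm row}\|w\|_{\rm HS}).\tag{5.1}$$

Let $g$ be a centered Gaussian vector with covariance $\Gamma$. If $\|\Gamma\|\lesssim1$, then

$$\begin{aligned}\mathbb E\|X\operatorname{diag}(g)Y\|_{\rm row}&\lesssim\|X\|\|Y\|_{\rm row},\\ \mathbb E\|X\operatorname{diag}(g)Y\|&\lesssim\|X\|\|Y\|_{\rm row}+\|X^T\|_{\rm row}\|Y\|.\end{aligned}\tag{5.2}$$

Indeed, adding an independent Gaussian and using Jensen's inequality reduces to $\Gamma=I$. The first bound then follows from Gaussian concentration for each row. The second follows from the matrix Gaussian series inequality [14, Theorem 4.1.1]:

$$\mathbb E\Big\|\sum g_\alpha M_\alpha\Big\|\le O(\sqrt{\log m})\max\Big(\Big\|\sum M_\alpha M_\alpha^T\Big\|,\Big\|\sum M_\alpha^TM_\alpha\Big\|\Big)^{1/2}.$$

For arbitrary $\Gamma$ we have

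$$\mathbb E\big\|X\,Q[gg^T-\Gamma]\big\|_\infty\lesssim\|X\|_{\rm row}\|\Gamma\|_{\rm row}.\tag{5.3}$$

To see this, write each coordinate as $g^T\Lambda g-\mathbb Eg^T\Lambda g$, with $\Lambda$ symmetric, block diagonal and $\|\Lambda\|_{\rm HS}=O(\|X\|_{\rm row})$. Its variance is $2\operatorname{tr}(\Lambda\Gamma\Lambda\Gamma)=O(\|\Lambda\|_{\rm HS}^2\|\Gamma\|_{\rm row}^2)$. Gaussian hypercontractivity then gives (5.3).

*Proof of Proposition 5.1.* Put $s=\epsilon^{1/3}$. By (H2), $A\Pi\equiv EA$.

**Step 1: a random direction.** Let $z$ be a standard Gaussian vector and $g=\sigma z$. Define random linear maps on $\mathcal Y$ by

$$Mr=\Pi\,w(Er)\,g,\qquad\Delta_1r=EA\,w(Er)\,g,\qquad\Delta_2r=Q(g,Mr)-\mathbb EQ(g,Mr).$$

Then $AM\equiv\Delta_1$. Also $\mathbb EQ(g,Mr)=Q[\Pi w(Er)C]$. So (H2), (H3) and (5.1) give

$$Q(g,M\,\cdot)\equiv E-AhE+\Delta_2+O^*(\epsilon),\tag{5.4}$$

with the error measured in operator norm.

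We claim that the following hold in expectation:

$$\|M\|+\|\Delta_2\|\lesssim1,\qquad\|M\|_{\rm row}+\|S\Delta_2\|_{\rm row}+\|\Delta_1\|+\|E\Delta_2\|\lesssim\epsilon.\tag{5.5}$$

The first bound follows from $\mathbb E\|g\|_\infty^2\lesssim1$. For the second, let $U$ be the matrix sending $r$ to the list of entries of $w(Er)$. Then $\|U\|\lesssim1$. Since the row norm is the $\ell^2\to\ell^\infty$ norm, also $\|U\|_{\rm row}\lesssim\epsilon$. In coordinates,

$$w(Er)g=J_0\operatorname{diag}(g')Ur,\qquad Q(g,\cdot)=J_1\operatorname{diag}(g')J_2.$$

Here the $J_k$ are bounded block-diagonal matrices, and $g'$ repeats each coordinate of $g$ at most three times. So (5.2) bounds $\|M\|_{\rm row}$ and $\|\Delta_1\|$.

For $\Delta_2$ we decouple. Let $\mathcal Q$ be bilinear, let $\bar g$ be an independent copy of $g$, and put $g_\pm=(g\pm\bar g)/\sqrt2$. Then $g_+$ and $g_-$ are independent, and

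$$\mathcal Q(g,g)-\mathcal Q(\bar g,\bar g)=\mathcal Q(g_+,g_-)+\mathcal Q(g_-,g_+).$$

By Jensen's inequality we may therefore replace $\Delta_2$, at the cost of a factor two, by $J_1\operatorname{diag}(g_+')J_2M_-$. Here $M_-$ is $M$ formed from $g_-$. Applying (5.2) conditionally on $g_-$ bounds $\|S\Delta_2\|_{\rm row}$ and $\|E\Delta_2\|$. This proves the claim.

Put $q=Q[gg^T-C]$. By (5.3) and Markov's inequality, we can fix $z$ so that (5.5) holds and

$$\|g\|_\infty+\|Sq\|_\infty\lesssim1,\qquad\|Eq\|_\infty+\|EABz\|_\infty\lesssim\epsilon.\tag{5.6}$$

**Step 2: exact right inverses.** Let $\mathcal B=\{\omega:\|\omega-\omega_0-sg\|_\infty\le s^{5/4}\}$. For $\omega\in\mathcal B$, write $A_\omega=D\varphi(\omega)$ and $Q_\omega=D^2\varphi(\omega)$. In operator norm,

$$A_\omega=A+sQ(g,\cdot)+O^*(s^{5/4}).$$

Set $S_1=S+hE-S\Delta_2+s^{-1}M$. By (5.4) and (5.5),

$$A_\omega S_1\equiv I+E\Delta_2+s^{-1}\Delta_1+O^*(s^{1/4})=I+O^*(s^{1/4}).$$

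Multiply on the right by the inverse of the last matrix. Since $\|S_1-S\|_{\rm row}\lesssim\epsilon/s$, we obtain $S_\omega$ with

$$A_\omega S_\omega\equiv I,\qquad\|S_\omega\|\lesssim s^{-1},\qquad\|S_\omega-S\|_{\rm row}\lesssim s^{1/4}.$$

Define $\Pi_\omega=\Pi-S_\omega\big(EA+(A_\omega-A)\Pi\big)$. Using $\|SE\|_{\rm row}\lesssim\epsilon$, we get

$$A_\omega\Pi_\omega\equiv0,\qquad\|\Pi_\omega\|\lesssim s^{-1},\qquad\|\Pi_\omega-\Pi\|_{\rm row}\lesssim s^{1/4}.$$

**Step 3: a starting point.** Let $\omega_1=\omega_0+sg-\frac12s^2Sq$. It lies within $O^*(s^2)$ of the center of $\mathcal B$. Taylor's theorem gives, in supremum norm,

$$\varphi(\omega_1)\equiv\varphi(\omega_0)+sEABz+\tfrac12s^2(Eq+Q[C])+O^*(s^3).$$

By (H1) and (5.6), $\varphi(\omega_1)-y$ is congruent to a vector of supremum norm at most $s^{23/8}$.

**Step 4: halving the error.** Suppose $\omega\in\mathcal B$ and $\varphi(\omega)-y\equiv r$, where $\|r\|_\infty\le\delta\le s^{23/8}$. Put

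$$\lambda=s^{1/8},\qquad\gamma=(\delta/\lambda)^{1/2}\le s^{11/8},\qquad Y=\Pi_\omega\big(B-\lambda\,w(r/\delta)\,\sigma\big).$$

Then $A_\omega Y\equiv0$, $\|Y\|_{\rm row}\lesssim1$ and $\|Y\|\lesssim s^{-1}$. With $w=w(r/\delta)$, we have entrywise

$$YY^T=C-\lambda(\Pi w\Pi+\Pi w^T\Pi)+O^*(\lambda^2).$$

By (H1) and (H3), in supremum norm,

$$\tfrac12\gamma^2Q_\omega[YY^T]\equiv-r+Ah(r)+O^*(\delta\lambda).\tag{5.7}$$

Let $u$ be a centered Gaussian vector with covariance $\gamma^2YY^T$, so that $A_\omega u\equiv0$. Put

$$v=-\tfrac12S_\omega Q_\omega[uu^T-\gamma^2YY^T].$$

Since $\|S_\omega\|_{\rm row}\lesssim1$, (5.3) lets us fix $u$ with $\|u\|_\infty\lesssim\gamma$ and $\|v\|_\infty\lesssim\gamma^2/s$. Let $\omega^+=\omega+u+v-h(r)$. Taylor's theorem and (5.7) give

$$\begin{aligned}\varphi(\omega^+)-y&\equiv r-A_\omega h(r)+\tfrac12\gamma^2Q_\omega[YY^T]+O^*(\gamma^3/s)\\&\equiv O^*(\delta\lambda+\gamma^3/s).\end{aligned}$$

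As $\gamma^3/s\le\delta s^{1/4}$, the new error is at most $\delta/2$. All these estimates are uniform in $\omega$ and $\delta$.

Iterate from $\omega_1$, halving $\delta$ each time. The step lengths sum to $O^*(s^{11/8})=o(s^{5/4})$, so the iterates stay in $\mathcal B$ and converge. The limit satisfies $\varphi(\omega)\equiv y$, and Step 2 gives the statement about its derivative. ∎

## 6. Proof of Theorem C

We return to the notation of §§3–4. On $V$, let $P_H$ multiply $f$ by $1_H$. Let $P_\Omega$ multiply $\hat a$ by $1_\Omega$ and annihilate $b$. These projections commute: if $H\ne\emptyset$, then $P_\Omega$ acts on $a$ by convolution with a function supported on $H$.

The *prescribed blocks* are the spatial blocks in $H$, and the $a$-blocks and special blocks with frequency in $\Omega$.

### A good point

Write $\varphi=(f_1,f_2)$. Each $(P_\Omega f_2)(x)$ has mean zero and gradient $O(m^{-\eta/2})$, so Lemma 3.1 applies to it. By this, Lemmas 4.2–4.4 and Markov's inequality, we can fix a value $\omega_0$ of $\omega(n)$ with the following properties.

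- **(i)** $|Y_{ij}|\le Km^{-1/2}$ for all monomials $Y$ and all $i\ne j$.
- **(ii)** There is a set $\mathcal X$ of at most $K$ unprescribed Fourier blocks such that, for every other unprescribed block $i$, we have $|G_{ii}|\lesssim\epsilon$, and the rows in block $i$ of every long monomial have norm at most $2\epsilon$.
- **(iii)** $\|\mathcal T\pi\|\le m^{-1/5}$.
- **(iv)** $|f_1(x)-f_2(x)|+|(P_\Omega f_2)(x)|\lesssim\epsilon$ for all $x$.

For (ii), take the unprescribed Fourier blocks with $\zeta_i>\epsilon^2$. From now on, matrices and $f_1,f_2$ are evaluated at $\omega_0$.

### Freezing blocks

We freeze the prescribed blocks and those in $\mathcal X$. Let $P$ project onto the frozen blocks, let $P'=I-P$, and put $\mathcal Y=\operatorname{ran}P'$. Since $P$ has rank $O(m^{1-\eta})$,

$$\|FP\|_{\rm row}=O(m^{-\eta/2}).\tag{6.1}$$

Let $y_*=P'(f_1,0)$. We use $\equiv$ for congruence modulo $\operatorname{ran}(I+F)+\mathbb Ry_*$, and let $\mathcal K$ be the intersection of this subspace with $\mathcal Y$. The extra direction $y_*$ accounts for Parseval's identity and will be removed at the end.

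We need to move errors out of the frozen blocks. Let $L=P(I+F)P$. Its eigenvalues on $\operatorname{ran}P$ have the form $1\pm\xi$, where $\xi$ is zero or a singular value of $P_H(P_\Omega+P_{\mathcal X})$. Here $P_{\mathcal X}$ is the projection of $V$ onto the blocks in $\mathcal X$.

The projections $P_H$ and $P_\Omega$ commute, and $\|P_HP_{\mathcal X}\|^2=O(|H||\mathcal X|/m)=o(1)$. So every $\xi$ is $1$ or $o(1)$. It follows that the pseudoinverse satisfies $\|L^+\|\le2$, and that

$$\mathcal N=\ker L\cap\operatorname{ran}P=\{v\in\operatorname{ran}P:Fv=-v\}$$

is supported on the prescribed blocks.

Put $\mathcal M=I-(I+F)L^+$. Then $\mathcal Mr-r\in\operatorname{ran}(I+F)$ for all $r$, and $\mathcal Mr\in\mathcal Y$ whenever $r\perp\mathcal N$. In particular:

- **(a)** $\mathcal M$ maps $\mathcal Y+\operatorname{ran}(I+F)$ into $\mathcal Y$.
- **(b)** Suppose $r$ vanishes on the prescribed blocks, is $O(1)$ on $\mathcal X$, and is $O^*(\epsilon)$ elsewhere. Then $\mathcal Mr\in\mathcal Y$, and $\|\mathcal Mr\|_\infty\lesssim\epsilon$ by (6.1).

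Let $y_0\in\operatorname{ran}P$ agree with $(f_0,f_0)$ on the prescribed blocks and with $\varphi(\omega_0)$ on $\mathcal X$. Let $\tilde\varphi$ be $P'\varphi$, as a function of the unfrozen angles, with its spatial blocks multiplied by a constant $\rho$. Choose $\rho$ so that the two components of $\tilde\varphi+y_0$ in $V\oplus V$ have equal norms. These norms do not depend on the angles, and $\rho=1+O(m^{-\eta})$. It suffices to solve

$$\tilde\varphi(\omega)+y_0\in\operatorname{ran}(I+F).\tag{6.2}$$

Let $\tilde A,\tilde B,Q$ be the restrictions of $A,B,D^2\varphi(\omega_0)$ to the unfrozen angles. Define $\tilde R,\tilde G,\tilde E,\tilde\Pi,\tilde C$ from $\tilde A,\tilde B$ as in §3. Identities (3.3) and (3.4) still hold.

For a monomial $Y$, let $\tilde Y$ be the same product with $\tilde R$ in place of $R$. Telescoping writes $\tilde Y-Y$ as a sum of $O(n)$ terms $Y'P(\tilde R-R)\tilde Y''$, with $Y',Y''$ monomials. So (i) gives

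$$\|P'(\tilde Y-Y)\|_{\rm row}+\|P'\tilde YP\|_{\rm row}\le Km^{-\eta/2}\le\epsilon.\tag{6.3}$$

We now check the hypotheses of Proposition 5.1 for $\tilde\varphi,\tilde A,Q,\tilde B$.

### Hypothesis (H2)

On $\mathcal Y$, define $S=-2\tilde A^T\tilde G$ and $E_*=\mathcal M\tilde E$. Then $I-S\tilde A=\tilde\Pi$. By (3.3),

$$\tilde AS=I-\tilde E-(I+F)\tilde G\quad\text{on }\mathcal Y.$$

So $E_*$ maps $\mathcal Y$ into $\mathcal Y$ by (a), and $\tilde AS\equiv I-E_*$.

The rows and columns of $E_*$ have norm $\lesssim\epsilon$ by (ii), (6.1) and (6.3). The rows of

$$SE_*=-2\tilde A^T\big(\tilde G\tilde E-\tilde G(I+F)PL^+\tilde E\big)$$

have norm $\lesssim\epsilon$ by (ii) and (6.3). So do the rows of $\tilde C-\tilde\Pi$, by (3.4). Thus (H2) holds with $E_*$ in the role of $E$.

### Hypothesis (H1)

Let $f'=(I-P_H)(I-P_\Omega)f_2$. The vector $(f',f')$ vanishes on the prescribed blocks. On all other blocks it is within $O^*(\epsilon)$ of $\varphi(\omega_0)$. This follows from (iv), because a bounded function supported on $H$ has Fourier coefficients $O(m^{-\eta})$. Therefore (b) applies to

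$$r_0=\tilde\varphi(\omega_0)+y_0-(f'+f_0,\,f'+f_0).$$

Put $y=\tilde\varphi(\omega_0)-\mathcal Mr_0\in\mathcal Y$. Then

$$\|\tilde\varphi(\omega_0)-y\|_\infty\lesssim\epsilon,\qquad y+y_0\in\operatorname{ran}(I+F).\tag{6.4}$$

Statement (b) also applies to $D_a(P'\varphi(\omega_0)-(f',f'))$, and likewise with $D_b$. Hence the vectors

$$y_a=P'D_a\varphi(\omega_0),\qquad y_b=P'D_b\varphi(\omega_0)$$

are negligible. By (ii), (6.3) and (H2), $\operatorname{bd}\tilde C=I+O^*(\epsilon)$. So (3.1) gives $Q[\tilde C]=-y_a-2y_b+O^*(\epsilon)$, which is negligible.

### Hypothesis (H3)

Let $r\in\mathcal Y$. Subtract multiples of $y_a$, $y_b$ and then $y_*$ to obtain $r'$ such that $\sum_i\langle r_i',\varphi_i\rangle$ vanishes separately over the $a$-blocks, the $b$-blocks and the spatial blocks. The coefficients are $O(\|r\|_1/m)$.

We solve $Q[w]+\tilde Ah=r'$ block by block, linearly and with bounded coefficients, taking $w$ symmetric. On a Fourier block, $\partial\varphi_i$ and $\partial^2\varphi_i$ form an orthogonal basis. On a spatial block, an orthonormal basis is

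$$\partial_\theta^2\varphi_i,\qquad\partial_\theta\varphi_i,\qquad\sin\theta\,\partial_\psi\varphi_i+\cos\theta\,\partial_\theta\partial_\psi\varphi_i.$$

Let $\Lambda=\tilde Aw\tilde A^T$. Differentiating the constant $|\varphi_i|^2$ twice gives $\langle r_i',\varphi_i\rangle=-\operatorname{tr}\Lambda_i$. So $\Lambda$ has trace zero on each of the three kinds of blocks.

To make $\Lambda$ orthogonal to $\mathcal D$, it remains to cancel its trace on the spatial $a$-part. On the unfrozen spatial blocks, consider

$$w_x^\circ=\operatorname{diag}(\sin^2\theta_x,-1),\qquad h_x^\circ=(-\sin\theta_x\cos\theta_x,\,0).$$

This pair satisfies $Q[w^\circ]+\tilde Ah^\circ=0$, so it preserves the three traces above. It contributes $\sum_{x\notin H}\sin^4\theta_x$ to the remaining trace. That sum is at least $m/5$, because (iv) gives $\sum_x\sin^2\theta_x=(\frac12+o(1))m$.

Adding the appropriate multiple of this pair gives linear maps $w_0(r)$ and $h_0(r)$, bounded by $O(1)$ in both $\ell^2$ and $\ell^\infty$, with

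$$Q[w_0]+\tilde Ah_0=r',\qquad\Lambda(r):=\tilde Aw_0(r)\tilde A^T\in\operatorname{ran}\pi.$$

By (ii) and (6.3), $\tilde\Pi$ differs from $\Pi'=I+2\tilde A^TG'\tilde A$ by $O^*(\epsilon)$ in row norm. Moreover,

$$\operatorname{bd}(\Pi'w_0\Pi')=w_0+4\tilde A^T\mathcal T(\Lambda)\tilde A.$$

Using (5.1) and the negligibility of $y_a$ and $y_b$, we obtain

$$Q[\tilde\Pi w_0(r)\tilde\Pi]+\tilde Ah_0(r)\equiv(I+T_1+T_2)r,\qquad T_1r=4Q[\tilde A^T\mathcal T(\Lambda(r))\tilde A].$$

Here $T_2$ has norm $\lesssim\epsilon$ on both $\ell^2$ and $\ell^\infty$. By (iii), (i) and (5.1),

$$\|T_1\|_{2\to2}=O(m^{-1/5}),\qquad\|T_1\|_{2\to\infty}\le Km^{-1/2},\qquad\|T_1\|_{\infty\to\infty}\lesssim1.$$

The first two bounds give $\|T_1^2\|_{\infty\to\infty}\le Km^{-1/5}$. Hence $(T_1+T_2)^2$ has norm $o(1)$ on both spaces, and $(I+T_1+T_2)^{-1}$ has norm $\lesssim1$ on both. Composing $w_0$ and $h_0$ with this inverse proves (H3).

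### Conclusion

Proposition 5.1 gives a point $\omega$ within $o(1)$ of $\omega_0$ in supremum norm, and $c\in\mathbb R$, such that

$$\tilde\varphi(\omega)-y-cy_*\in\operatorname{ran}(I+F).$$

Applying $I-F$ and using (6.4) shows that $c=o(1)$. By (6.4) again, the two components of $\tilde\varphi(\omega)+y_0-cy_*$ are equal. The two components of $\tilde\varphi(\omega)+y_0$ have equal norms by the choice of $\rho$. Comparing norms gives

$$c^2\|y_*\|_2^2=2c\,\langle y_*,\tilde\varphi(\omega)\rangle=2c\,(1+o(1))\|y_*\|_2^2.$$

Hence $c=0$, and (6.2) holds. So $\tilde\varphi(\omega)+y_0=(f,f)$, and this $f$ has all the required values and moduli.

Finally, suppose $H=\emptyset$. By the last assertion of Proposition 5.1, each $r\in V$ satisfies

$$(r,0)=D\tilde\varphi(\omega)\xi+(v,v)+c'y_*$$

for some $\xi$, some $v\in V$ and some $c'\in\mathbb R$. The second component shows that $v$ is tangent to the torus (2.1). Pairing the first component with $f(x)$ gives

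$$\langle r(x),f(x)\rangle=\langle v(x),f(x)\rangle+c'\langle f_1(x),f(x)\rangle.$$

The left side is an arbitrary vector in $\mathbb R^m$. So the differential of $f\mapsto(|f(x)|^2)_x$ has rank at least $m-1$, and by Parseval the rank is exactly $m-1$. This proves Theorem C, and with it Theorems A and B. ∎
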